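\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corr}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\title{Liouville Fillings of Prequantization Bundles\\ and Symplectic Hyperplane Sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that over any closed integral symplectic manifold, the prequantization bundles of all sufficiently large degrees are Liouville fillable.
Thus every such manifold, after scaling, is a symplectic hyperplane section of a closed symplectic manifold.
As an application, in every dimension the standard lens space $S^{2n+1}/\Z_k$ is Liouville fillable for large $k$, although for $n\ge 2$ it is the link of a rigid singularity and has no Stein filling.
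The fillings are disc bundles. Their symplectic forms are obtained by a deformation near a Donaldson divisor which brings its wrapping number to zero.
\end{abstract}

\tableofcontents

\section{Introduction}

By an {\it integral symplectic manifold} we mean a closed symplectic manifold $(B^{2n},\omega)$ together with a principal circle bundle $Y\to B$ and a connection form $\alpha$ with $d\alpha=\omega$.
The circle is $\R/\Z$, and pull-backs by bundle projections are left out of the notation.
For $k\ge1$, the circle bundle $Y_k=Y/\Z_k$ carries the connection form $\alpha_k=k\alpha$.
The contact manifold $(Y_k,\ker\alpha_k)$ is the {\it prequantization bundle of degree $k$}.

Let $X_k=Y_k\times_{S^1}\C$ be the associated line bundle and let $\rho=\pi|z|^2$.
The form $\rho\alpha_k$ extends smoothly over the zero section.
The form $d(\rho\alpha_k)+t\omega$ is symplectic for $t>0$. At $t=0$ it becomes exact, but it also degenerates along the whole zero section.

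\begin{defn}
A {\bf Liouville filling} of a contact manifold is a compact manifold bounded by it, with a $1$-form $\lambda$ such that $d\lambda$ is symplectic and $\lambda$ restricts on the boundary to a contact form for the given structure, inducing the boundary orientation.
A {\bf hyperplane section} of a closed symplectic manifold $(M,\Omega)$ is a closed symplectic submanifold of codimension two which is Poincar\'e dual to $[\Omega]$.
\end{defn}

The complement of a hyperplane section gives a Liouville filling of its prequantization bundle. Conversely, one closes up a filling by collapsing the circles in its boundary (see \cite{Gi}).

\subsection{Motivation}

In algebraic geometry, being a hyperplane section is a severe restriction.
Sommese \cite{So} showed that many manifolds, among them all abelian varieties of dimension at least two, are never ample divisors.
There is a local version of this phenomenon. By Schlessinger's theorem \cite{Sc}, the singularity $\C^{n+1}/\Z_k$, which is the cone over $(\C P^n,\mathcal O(k))$, is rigid for $n\ge2$. In particular it has no Milnor fibre to fill its link.

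The known symplectic results point in the same direction.
Topological obstructions to Stein fillings of prequantization bundles were found by Eliashberg, Kim and Polterovich \cite{EKP} and by Popescu-Pampu \cite{PP}. Kwon and Oba \cite{KO} studied which rational ruled surfaces are hyperplane sections.
Liouville fillings are harder to obstruct.
Eliashberg conjectured that $\R P^{2n+1}$ has none for $n\ge2$.
This was proved by Zhou \cite{Z1,Z2} (see also \cite{GN}), who obtained the same conclusion for a long list of other quotient singularities and asked how Liouville fillability is related to the algebraic geometry of the singularity.

Existence results are scarcer.
Liouville domains which are not Weinstein were constructed by McDuff \cite{Mc}, Geiges \cite{Ge}, and Massot, Niederkr\"uger and Wendl \cite{MNW} from special locally homogeneous spaces. They were used in \cite{BCS} to separate Liouville from Stein fillability.
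Auroux found disconnected hyperplane sections of $T^4$ (see \cite{Gi}).
None of these constructions allows one to prescribe $B$.
This leaves two questions.

(i) Is every integral symplectic manifold a hyperplane section, after scaling its form?

(ii) Does Schlessinger's theorem have a symplectic counterpart? That is, is $S^{2n+1}/\Z_k$ without Liouville fillings for all $n,k\ge2$?

\subsection{Main Results}

Both questions are answered by the following theorem.

\begin{thm}\label{MAIN}
Let $(B^{2n},\omega)$ be an integral symplectic manifold.
There is $k_0$ such that for every $k\ge k_0$, the line bundle $X_k$ carries a $1$-form $\Lambda$ with $d\Lambda$ symplectic and $\Lambda=\rho\alpha_k$ outside a compact set.
The form $d\Lambda$ is joined to $d(\rho\alpha_k)+\omega$ by a path of symplectic forms.

In particular, $(Y_k,\ker\alpha_k)$ has a Liouville filling diffeomorphic to the disc bundle over $B$.
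\end{thm}

\begin{corr}\label{section}
For $k\ge k_0$, $(B,k\omega)$ is a hyperplane section of a closed symplectic manifold $M$ which is an $S^2$-bundle over $B$.
The restriction $H^2(M;\R)\to H^2(B;\R)$ is not injective, so the Lefschetz hyperplane theorem fails for this pair when $n\ge2$.
\end{corr}

For instance, every even dimensional torus is a hyperplane section.
The fillings in Theorem \ref{MAIN} cannot be traded for Stein fillings.

\begin{corr}\label{lens}
If $n\ge2$, then for all large $k$ the contact manifold $(Y_k,\ker\alpha_k)$ is Liouville fillable but not Stein fillable.
In particular, this holds for the standard lens spaces $S^{2n+1}/\Z_k$.
\end{corr}

We do not estimate $k_0$.
Some lower bound is necessary, and it cannot be independent of the dimension: by \cite[Theorem 1.2]{Z1}, for each odd prime $p$ there is an $n$ for which $S^{2n+1}/\Z_p$ has no Liouville filling.

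\subsection{A Flowchart for the Proof}

Our starting point is the method of Li and Mak \cite{LM}, which builds on Gay and Stipsicz \cite{GS}.
They read the convexity of a divisor complement from the wrapping numbers of a primitive, and they adjust these numbers by deforming the symplectic form near the divisor.
We apply this idea to the non-compact divisor $X_k|_D$, where $D\subset B$ is a Donaldson divisor.
The form $d(\rho\alpha_k)+t\omega$ is exact on its complement, with wrapping number a negative multiple of $t$. We want to bring this number to zero.

Ordinary inflation cannot do so, because the form on $X_k|_D$ degenerates at the last moment.
Instead, we cut out a small concave neighborhood of $D$ and close it up to a sphere bundle over $D$.
The part of $X_k$ above it becomes a bundle over $D$ whose fibre has two more dimensions.
Repeating this trades base for fibre:
\[
\begin{array}{lccccccc}
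\text{base:}& B&\rightsquigarrow& D&\rightsquigarrow&\cdots&\rightsquigarrow&\text{a finite set}\\[2pt]
\text{fibre:}& \C&\rightsquigarrow&\C[N_1]&\rightsquigarrow&\cdots&\rightsquigarrow&\C[N_1]\cdots[N_n].
\end{array}
\]
Here $W[N]$ is a $W$-bundle over $S^2$, twisted by $N$ rotations.
Going from left to right, we show that each fibre has Liouville forms, in highly connected families (Proposition \ref{twist}).
Going back, we show that a deformation to an exact form at one stage produces such a deformation at the previous stage (Proposition \ref{induction}).

Two classical ideas enter Proposition \ref{twist}.
One is the relation between Hamiltonian loops and the curvature of bundles over $S^2$, used by Polterovich \cite{Po}.
The other is the trick of Eliashberg and Polterovich \cite{EP} which turns a non-negative loop into a positive one by combining conjugates of it.
We also use Thurston's construction of symplectic forms on bundles \cite{Th} and Lerman's symplectic cut \cite{Le}.
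Apart from standard facts from \cite{MS}, the only result we quote in the proofs is Donaldson's.

\begin{thm}[\cite{Do}]\label{Donaldson}
If $(B,\omega)$ is an integral symplectic manifold of positive dimension, then for every large integer $\nu$ there is a closed symplectic submanifold $D\subset B$ of codimension two with $PD[D]=\nu[\omega]$ in $H^2(B;\R)$.
\end{thm}

Section \ref{bundles} sets up the bundles we use.
Section \ref{twisting} constructs Liouville forms on the fibres.
Theorem \ref{MAIN} and its corollaries are proved in Section \ref{deflation}.

\section{Bundles with Conical Fibres}\label{bundles}

All families below are smooth and have compact parameter spaces.
When a condition is imposed outside a compact set or near a submanifold, the compact set and the neighborhood are independent of the parameter.
Concatenated paths are reparametrized so as to be smooth.

\subsection{Cones}

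A {\it cone of height $\ell$} is a manifold $W$ with an action of a torus $T$ of rank $\ell+1$, a generator $h$ of a circle in $T$, an invariant function $\rho$, an invariant $1$-form $\lambda_0$, and {\it marked hypersurfaces} $V_1,\dots,V_\ell$ with associated circles $\Gamma_1,\dots,\Gamma_\ell\subset T$.
Cones are defined inductively.

The cone of height $0$ is $\C$, with the standard circle action, $\rho=\pi|z|^2$ and $\lambda_0=\frac12(x\,dy-y\,dx)$.

Suppose $W$ is a cone of height $\ell$ and $N$ is a positive integer.
Let $\Sigma$ be the sphere with action-angle coordinates $(u,\theta)\in[0,N]\times\R/\Z$ and area form $\sigma=du\wedge d\theta$.
Let $Q_\Sigma\to\Sigma$ be the principal $T$-bundle with a connection $A_\Sigma$ of curvature $\sigma h$.
We trivialize it over the disc $\{u<N\}$ so that the connection is $u\,d\theta\,h$.
The rotation $\partial_\theta$ extends to a circle of automorphisms of $(Q_\Sigma,A_\Sigma)$, and $\partial_\theta-Nh$ fixes the fibre over the pole $u=N$ pointwise.
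We put
\[
W[N]=Q_\Sigma\times_TW,\qquad T'=T\times S^1,
\]
where the new circle is generated by $\partial_\theta$.
The element $h$ and the function $\rho$ are inherited from $W$.
The form $\lambda_0'$ equals $\lambda_0$ on the fibres and vanishes on horizontal vectors. Over $\{u<N\}$,
\begin{equation}\label{lambda'}
\lambda_0'=\lambda_0+\rho u\,d\theta .
\end{equation}
The marked hypersurfaces are the $Q_\Sigma\times_TV_j$ with their old circles, together with the fibre $V_{\ell+1}$ over $u=N$, with the circle $\Gamma_{\ell+1}$ generated by $\partial_\theta-Nh$.
This is a cone of height $\ell+1$.

The following properties are immediate by induction.
A cone $W$ is a Hermitian line bundle over $(S^2)^\ell$ with $\rho=\pi|\cdot|^2$. The torus acts by unitary bundle maps, and $h$ generates scalar multiplication.
The hypersurface $V_j$ is the preimage of a point of the $j$-th sphere, and it is a component of the fixed set of $\Gamma_j$.
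Multiplication by $\sqrt c$, denoted $\delta_c$, satisfies $\delta_c^*\lambda_0=c\lambda_0$.
On $\{\rho>0\}$ the form $d\lambda_0$ is symplectic and $\delta_{e^t}$ is the Liouville flow.
The moment map $\mu$, defined by evaluating $\lambda_0$ on the generators of $T$, satisfies
\begin{equation}\label{mu}
\langle\mu,h\rangle=\rho,\qquad |\mu|\le C\rho .
\end{equation}

A form, vector field or diffeomorphism is called {\it regular} if, for each $j$, it is $\Gamma_j$-invariant near $V_j$.
Since $T$ is abelian, this also makes sense on any associated bundle $Q\times_TW$.
A regular vector field is tangent to the marked hypersurfaces, and its flow is regular.

Let $\mathcal L(W)$ be the set of regular $1$-forms $\lambda$ on $W$ such that $d\lambda$ is symplectic everywhere and $\lambda=\lambda_0$ outside a compact set.

\begin{defn}
An {\bf $m$-filling} of $W$ consists of a closed $m$-connected manifold $U$ with a free $T$-action, and a family $\lambda_v\in\mathcal L(W)$, $v\in U$, such that $\lambda_{vg}=g^*\lambda_v$ for $g\in T$.
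\end{defn}

The cone $\C$ has an $m$-filling for every $m$: take $U$ to be an odd dimensional sphere and $\lambda_v=\lambda_0$.

Let $Q\to B$ be a principal $T$-bundle.
An equivariant map $q:Q\to U$ puts a Liouville form $\lambda_q$ on each fibre of $Q\times_TW$.
Such maps are the sections of a bundle with fibre $U$.
Hence, if $\dim B\le m$, they exist and any two are homotopic. Moreover, one which is given near a closed subset extends to all of $B$, after shrinking the neighborhood.

\subsection{Horizontal Forms}

Let $X=Q\times_TW\to B$, and let $\Lambda$ be a $1$-form such that $d\Lambda$ is non-degenerate on the fibres.
The $d\Lambda$-orthogonal complement of the fibre at a point of $X$ projects isomorphically to the tangent space of $B$.
We denote by $R(\Lambda)$ the restriction of $d\Lambda$ to this complement, viewed as a $2$-form on $B$ which depends on the point of $X$.
We use three standard facts.

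(R1) For a closed $2$-form $\eta$ on $B$, the form $d\Lambda+\eta$ is symplectic if and only if $R(\Lambda)+\eta$ is non-degenerate everywhere.
For a $1$-form $\beta$ on $B$, we have $R(\Lambda+\beta)=R(\Lambda)+d\beta$.

(R2) If $\phi$ is a diffeomorphism covering the identity and $d\Lambda_1=c\,\phi^*d\Lambda_2$, then $R(\Lambda_1)=c\,R(\Lambda_2)\circ\phi$.

(R3) On a product, let $\lambda$ and $K_j$ be a $1$-form and functions on the fibre, and let $\beta_j$ be $1$-forms on the base. With the appropriate sign convention for the Poisson bracket,
\[
R\Big(\lambda+\sum_jK_j\beta_j\Big)=\sum_jK_j\,d\beta_j+\sum_{i<j}\{K_i,K_j\}\,\beta_i\wedge\beta_j .
\]

For a connection $A$ on $Q$, let $\Lambda_A$ (resp. $\Lambda_{A,q}$) be the $1$-form on $X$ which equals $\lambda_0$ (resp. $\lambda_q$) on the fibres and vanishes on $A$-horizontal vectors.
Both are regular, and they agree outside a compact set.
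In a local trivialization, $\Lambda_A=\lambda_0+\langle\mu,A\rangle$.
Functions of $\mu$ Poisson commute, so (R3) gives, on $\{\rho>0\}$,
\begin{equation}\label{abelian}
R\Big(\Lambda_A+\sum_jK_j(\mu)\beta_j\Big)=\langle\mu,F_A\rangle+\sum_jK_j(\mu)\,d\beta_j .
\end{equation}

\subsection{Operations on Admissible Pairs}

Let $B$ be closed and let $J$ be an almost complex structure on it.
We call $A$ {\it $J$-positive} if $\langle\mu(w),F_A\rangle$ tames $J$ whenever $\rho(w)>0$.
Assume this for the rest of the section. Then $d\Lambda_A$ is symplectic on $\{\rho>0\}$.

\begin{defn}
An {\bf admissible pair} $(\Lambda,\eta)$ consists of a regular $1$-form $\Lambda$ on $X$, equal to $\Lambda_A$ outside a compact set, and a closed $2$-form $\eta$ on $B$, such that $d\Lambda+\eta$ is symplectic.
\end{defn}

We do not ask the fibres to be symplectic for an admissible pair.

\begin{lemma}\label{operations}
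Let $(\Lambda_s,\eta_s)$ be a path of admissible pairs.

(a) For any positive function $c_s$, the pairs $(c_s\delta_{1/c_s}^*\Lambda_s,\ c_s\eta_s)$ are admissible.

(b) If $\zeta$ is a sufficiently $C^0$-small closed $2$-form on $B$, then all the pairs $(\Lambda_s,\eta_s+\zeta)$ are admissible.

(c) Let $\beta_s$ be $1$-forms on $B$, and let $\chi$ be a function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.
For large $\rho_*$, the pairs $(\Lambda_s-\ch i(\rho/\rho_*)\beta_s,\ \eta_s+d\beta_s)$ are admissible.
\end{lemma}

\begin{proof}
Part (a) follows from $\delta_c^*\Lambda_A=c\Lambda_A$.
Choose a metric $g$ on $\{\rho>0\}$ with $\delta_c^*g=cg$.
In this metric $d\Lambda_A$ is uniformly non-degenerate. A $p$-form pulled back from $B$ has norm $O(\rho^{-p/2})$, and $d(\chi(\rho/\rho_*))$ has norm $O(\rho^{-1/2})$ uniformly in $\rho_*$.
Together with compactness, this gives (b).
In (c), the symplectic form is unchanged on $\{\rho\le\rho_*\}$, and elsewhere it differs from $d\Lambda_A$ by $O(1/\rho_*)$.
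\end{proof}

Now fix an $m$-filling of $W$ with $m\ge\dim B$.
A regular $1$-form $\Lambda$ on $X$ is {\it fibred} if it equals $\Lambda_A$ outside a compact set and restricts on the fibres to $\lambda_q$ for some $q$.
A {\it Thurston pair} for a symplectic form $\omega$ taming $J$ is a pair $(\Lambda,t\omega)$ such that $\Lambda$ is fibred, $t>0$, and $R(\Lambda)+t\omega$ tames $J$ everywhere.
It is admissible by (R1).

\begin{lemma}\label{Thurston}
If $\Lambda$ ranges over a compact family of fibred forms, then $(\Lambda,t\omega)$ is a Thurston pair for all large $t$.
Any two Thurston pairs are joined by a path of Thurston pairs.
\end{lemma}

\begin{proof}
Outside a compact set, $R(\Lambda)=\langle\mu,F_A\rangle$ tames $J$. On the compact set, $R(\Lambda)$ is bounded. This proves the first claim.
A fibred form is joined to the corresponding $\Lambda_{A,q}$ by a segment of fibred forms, and any two maps $q$ are homotopic.
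To join two Thurston pairs, increase $t$, follow such a path of fibred forms, and decrease $t$.
\end{proof}

\section{Twisting over a Sphere}\label{twisting}

This section is devoted to the following result.

\begin{prop}\label{twist}
Given $\ell$ and $m'$, there is $m$ with the following property.
Let $W$ be a cone of height $\ell$ with an $m$-filling $(U,\lambda)$.
Then for all large $N$, there are an $m'$-filling $(U',\lambda')$ of $W[N]$ and a $T$-equivariant map $\hat q:U'\times_{T'}Q_\Sigma\to U$ such that

(a) on the fibres of $W[N]\to\Sigma$, the forms $\lambda'_v$ restrict to the forms $\lambda_{\hat q}$;

(b) $R(\lambda'_v)$ is everywhere a positive multiple of $\sigma$;

(c) near $u=N$, the map $\hat q$ is constant along horizontal lifts of the meridians of $\Sigma$.
\end{prop}

The horizontal form is naturally positive where $\rho$ is large, and the Liouville flow makes its negative part as small as we like.
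The point is to bring a fixed amount of positivity from infinity to every point of the fibre.

\subsection{A Key Lemma}

\begin{lemma}\label{cover}
Let $\lambda_*\in\mathcal L(W)$ and $\rho_0>0$.
There are Hamiltonian isotopies $g_1^s,\dots,g_M^s$, $s\in[0,1]$, of $(W,d\lambda_*)$, generated by compactly supported regular functions, such that the sets $g_j^1(\{\rho>\rho_0\})$ cover $W$.
\end{lemma}

\begin{proof}
We include the constant isotopy. By compactness of $\{\rho\le\rho_0\}$, it is then enough to reach a given point $w$ from $\{\rho>\rho_0\}$.

Let $I=\{j: w\in V_j\}$ and $V_I=\bigcap_{j\in I}V_j$, with $V_\emptyset=W$.
The torus $\Gamma_I$ generated by the $\Gamma_j$, $j\in I$, preserves $d\lambda_*$ near $V_I$, and $V_I$ is a component of its fixed set. So $V_I$ is symplectic.
The fibre through $w$ of the line bundle $W\to(S^2)^\ell$ lies in $V_I$ and misses the other marked hypersurfaces.
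Choose a path in this fibre from $\{\rho>\rho_0\}$ to $w$. It is a trajectory of some time-dependent Hamiltonian on $V_I$ supported close to the path.

Extend this function to $W$, with compact support in a small $\Gamma_I$-invariant neighborhood of the path which misses the $V_j$, $j\notin I$. Then average it over $\Gamma_I$.
The result is regular. Its Hamiltonian vector field is $\Gamma_I$-invariant, hence tangent to $V_I$, and so it extends the original one.
\end{proof}

\subsection{Proof of Proposition \ref{twist}}

Let $U'$ be a product of $\ell+2$ odd dimensional spheres of dimension greater than $m'$, with the standard free action of $T'$.
Put $P=U'/T'$ and $m=\dim P+2$.

Given $(U,\lambda)$, fix $v_*\in U$ and write $\lambda_*=\lambda_{v_*}$.
Choose $\rho_0>0$ such that every $\lambda_v$ equals $\lambda_0$ near $\{\rho\ge\rho_0\}$, and let $g_1^s,\dots,g_M^s$ be as in Lemma \ref{cover}.
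Choose open balls $P_i\Subset P_i'\Subset P_i''$ in $P$, $1\le i\le L$, such that the $P_i$ cover $P$, and trivialize $U'$ over each $P_i''$.
None of these choices involves $N$. Let $N>L(M+1)$, and put
\[
S=U'\times_{T'}\Sigma,\qquad \hat Q=U'\times_{T'}Q_\Sigma,\qquad \mathcal X=\hat Q\times_TW=U'\times_{T'}W[N].
\]
Thus we have bundles $\mathcal X\to S\to P$.
An equivariant family of forms $\lambda'_v$, $v\in U'$, is the same thing as a family of forms on the fibres of $\mathcal X\to P$.
In this proof, all forms, connections and exterior derivatives are taken along the fibres over $P$.
We compare $2$-forms on the spheres using the orientation $\sigma$.

\subsubsection{Flat regions}

Consider the disjoint rotation invariant annuli
\[
\mathcal A_i=\{(i-1)(M+1)<u<i(M+1)\},\qquad 1\le i\le L .
\]
In each of them we make the following choices, omitting the index $i$.
Take a closed disc $\Delta$, and closed discs $\Delta_1,\dots,\Delta_M$ in its interior. Each $\Delta_j$ has oriented polar coordinates $(r,\phi)\in[0,4]\times\R/\Z$.
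We require that $\Delta_j$ meets the other $\Delta_{j'}$ only in its part $\{r>3\}$, and that some small closed disc $\Delta_0$ lies in the part $\{3<r<4\}$ of every $\Delta_j$.
For example, thicken $M$ arcs issuing from a point.

Fix a smooth function $\chi(r)$ which vanishes near $0$, is non-decreasing on $[0,1]$, equals $1$ on $[\frac12,2]$, has negative derivative on $(2,4)$, and equals $e^{-1/(4-r)}$ just below $4$.
Let $\beta_j=-\chi(r)\,d\phi$ on $\Delta_j$, extended by zero. Then
\begin{equation}\label{beta}
d\beta_j>0\ \text{ on }\{2<r<4\},\qquad |\beta_j|^2\sigma\le C\,d\beta_j\ \text{ on }\{3\le r\le4\}.
\end{equation}
Call $\{r<1\}\subset\Delta_j$ the $j$-th {\it core}. On it, $-d\beta_j$ is non-negative and has integral $1$.

Choose a non-negative $2$-form $\sigma_i$ on $\Sigma$ which equals $-d\beta_j$ on the $j$-th core, vanishes near the rest of $\Delta$, equals $\sigma$ outside a compact subset of $\mathcal A_i$, and has integral $M+1$ over $\mathcal A_i$.
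Then $\sigma_i=\sigma+d\zeta_i$ for a $1$-form $\zeta_i$ compactly supported in $\mathcal A_i$.
Multiply $\zeta_i$ by a cut-off function $P\to[0,1]$ which is supported in $P_i''$ and equals $1$ near $\overline{P_i'}$. Let $\zeta$ be the sum of the resulting forms on $S$.

The connection $\hat A=A_\Sigma+\zeta h$ has curvature $(\sigma+d\zeta)h$, and $\sigma+d\zeta\ge0$.
We call the part $\overline{P_i'}\times(\Delta-\text{cores})$ of $S$ the $i$-th {\it flat region}.
Near it $\hat A$ is flat, and its holonomy around each core is $\exp(\pm h)=1$.
So $\hat Q$ has a section there which is parallel along the spheres.

Choose an equivariant map $\hat q:\hat Q\to U$ which sends these sections to $v_*$ and satisfies (c).
This is possible because the flat regions and the pole $u=N$ are mutually disjoint, and $\dim S=m$.
Let $\Lambda^0=\Lambda_{\hat A,\hat q}$.
Over a flat region, $\mathcal X$ is a product and $\Lambda^0=\lambda_*$.
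By (c), $\Lambda^0$ is also $\Gamma_{\ell+1}$-invariant over a neighborhood of $u=N$.

\subsubsection{Making the negative part small}

On $\{\rho\ge\rho_0\}$ we have $\Lambda^0=\Lambda_{\hat A}$ and $R(\Lambda^0)=\rho(\sigma+d\zeta)\ge0$.
By compactness, $R(\Lambda^0)\ge-C_0\sigma$ everywhere, for some $C_0>0$.

Let $\Phi^t$ be the Liouville flow of $\lambda_{\hat q}$ on the fibres of $\mathcal X\to S$. It is complete and regular, and on $\{\rho\ge\rho_0\}$ it equals $\delta_{e^t}$ for $t\ge0$.
Put
\[
\Lambda^t=e^{-t}(\Phi^t)^*\Lambda^0,\qquad t\ge0 .
\]
This form has the same restriction to the fibres as $\Lambda^0$.
It equals $\Lambda^0$ on $\{\rho\ge\rho_0\}$ and over the flat regions.
By (R2),
\begin{equation}\label{small}
R(\Lambda^t)\ge-\varepsilon\sigma,\qquad \varepsilon=C_0e^{-t}.
\end{equation}

\subsubsection{A gain independent of $t$}

Let $f=\varphi(\rho)^2$, where $\varphi$ is smooth with values in $[0,1]$, is positive exactly on $(\rho_0,\infty)$, and equals $1$ for large $\rho$.
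Fix $i$, and choose $\psi:P\to[0,1]$ with support in $P_i'$ and equal to $1$ on $P_i$.
Let $s(r)$ be a non-decreasing function equal to $0$ near $[0,1]$ and to $1$ near $[2,4]$.
For $p\in P_i'$, put $g_{j,r}=g_j^{\psi(p)s(r)}$.
Let $G_{j,r}$ be the compactly supported Hamiltonian of the isotopy $r\mapsto g_{j,r}$, with the convention that $dG_{j,r}$ is the contraction of $d\lambda_*$ with the velocity field.

For a small constant $\kappa>0$, define over $\Delta_j$
\[
\Theta_j=G_{j,r}\,dr+\kappa\psi\,(f\circ g_{j,r}^{-1})\,\beta_j .
\]
Outside the core, this formula uses the product structure over the flat region.
Over the core it reads $\kappa\psi f\beta_j$, which needs no trivialization because $f$ is $T$-invariant.
The forms $\Theta_j$ extend by zero, are regular, and vanish on the fibres.
Let $\Theta$ be their sum over all $i$ and $j$.
We compute $R=R(\Lambda^t+\Theta)$ over $P_i'\times\bigcup_j\Delta_j$.

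{\it Over a core.} Nothing has changed on $\{\rho\le\rho_0\}$.
On $\{\rho\ge\rho_0\}$, formula \eqref{abelian} gives $R=(\rho-\kappa\psi f)\sigma_i$. This is non-negative if $\kappa\le\rho_0$.

{\it Over $\{1\le r\le2\}\subset\Delta_j$.} The diffeomorphism $(r,\phi,w)\mapsto(r,\phi,g_{j,r}(w))$ pulls $d(\lambda_*+\Theta_j)$ back to $d(\lambda_*-\kappa\psi f\,d\phi)$.
So $R=0$, by (R2) and (R3).

{\it Over the union of the annuli $\{2\le r\le4\}$.} Here the form is $\lambda_*+\kappa\psi\sum_jf_j\beta_j$, where $f_j=\varphi_j^2$ and $\varphi_j=\varphi(\rho)\circ(g_j^{\psi})^{-1}$. By (R3),
\[
R=\kappa\psi\sum_jf_j\,d\beta_j+\kappa^2\psi^2\sum_{j<j'}4\varphi_j\varphi_{j'}\{\varphi_j,\varphi_{j'}\}\,\beta_j\wedge\beta_{j'} .
\]
The brackets are bounded, because the $\varphi_j$ are constant outside a compact set.
Two discs overlap only where the second inequality of \eqref{beta} holds for both. Hence
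\[
\varphi_j\varphi_{j'}|\beta_j||\beta_{j'}|\,\sigma\le C(f_j\,d\beta_j+f_{j'}\,d\beta_{j'}).
\]
We can therefore fix $\kappa\le\rho_0$, independent of $t$, such that $R\ge\frac12\kappa\psi\sum_jf_j\,d\beta_j\ge0$ on this region.

For $p\in P_i$, the function $\sum_jf_j$ is positive on all of $W$ by Lemma \ref{cover}, and it equals $M$ outside a compact set.
Let $\mathcal G\subset S$ be the union over $i$ of the sets $P_i\times\Delta_0$.
We have found $\delta>0$, {\it independent of $t$}, such that
\begin{equation}\label{gain}
R(\Lambda^t+\Theta)\ge-\varepsilon\sigma\ \text{ everywhere},\qquad R(\Lambda^t+\Theta)\ge\delta\sigma\ \text{ over }\mathcal G .
\end{equation}

\subsubsection{Spreading the gain}

Over each $P_i$, choose a $1$-form on $\Sigma$ whose differential is $\sigma$ outside $\Delta_0$ and which equals $(u-N)d\theta$ near $u=N$.
Patching these with a partition of unity subordinate to the $P_i$, we get a $1$-form $\vartheta$ on $S$, independent of $t$. It satisfies $d\vartheta=\sigma$ outside $\mathcal G$ and $d\vartheta\ge-C_1\sigma$ everywhere.
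Now take $t$ so large that $2C_1\varepsilon<\delta$. By \eqref{gain} and (R1), the form
\[
\Lambda=\Lambda^t+\Theta+2\varepsilon\vartheta
\]
has $R(\Lambda)>0$ everywhere.

It remains to restore the form at infinity.
For $\rho$ larger than some $\rho_1$, we have $\Lambda=\lambda_0'+\rho\zeta+\vartheta'$, where $\vartheta'$ is a $1$-form on $S$.
There we replace $\Lambda$ by $\lambda_0'+\chi_1(\rho)(\rho\zeta+\vartheta')$, where $\chi_1$ decreases from $1$ near $\rho_1$ to $0$ near $\rho_1+1$.
By \eqref{abelian}, the new horizontal form is $(1-\chi_1)\rho\sigma+\chi_1R(\Lambda)>0$.

The resulting family of forms equals $\lambda_0'$ outside a compact set and has symplectic differential by (R1).
Every step preserved regularity along $V_1,\dots,V_{\ell+1}$ and the restriction to the fibres of $\mathcal X\to S$.
So it is an $m'$-filling satisfying (a), (b) and (c). \qed

\section{Deformation near a Donaldson Divisor}\label{deflation}

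\subsection{The Inductive Statement}

Let $(B,\omega)$ be an integral symplectic manifold, not necessarily connected, and let $J$ be tamed by $\omega$.
For a principal $T$-bundle with connection $(Q,A)$ over $B$, let $(Q_k,A_k)$ be its tensor product with $(Y_k,\alpha_k)$ along the circle generated by $h$.
Its curvature is $F_A+k\omega h$. By \eqref{mu}, $A_k$ is $J$-positive for large $k$.

\begin{prop}\label{induction}
For all $n,\ell\ge0$ there is $m(n,\ell)\ge2n$ with the following property.
Let $W$ be a cone of height $\ell$ with an $m(n,\ell)$-filling, and let $(B^{2n},\omega,J,Q,A)$ be as above.
Then for all large $k$, every Thurston pair on $X=Q_k\times_TW$ is the beginning of a path of admissible pairs
\[
(\Lambda_s,t_s\omega),\quad s\in[0,1],\qquad\text{with } t_s>0\text{ for }s<1\text{ and }t_1=0 .
\]
\end{prop}

We begin with two reductions.
By Lemma \ref{Thurston}, it is enough to find such a path for one Thurston pair.
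Moreover, the statement does not depend on $A$.
Indeed, let $\bar A$ be another connection, and take $k$ so large that $A_k$ and $\bar A_k$ are both $J$-positive.
Given a path for $A$, add $\chi(\rho)\langle\mu,\bar A-A\rangle$ to every $\Lambda_s$, where $\chi$ increases from $0$ to $1$ within the region where all $\Lambda_s$ equal $\Lambda_{A_k}$.
By \eqref{abelian}, the horizontal form in that region is a convex combination of two forms taming $J$.
Since $t_s\ge0$, we obtain a path for $\bar A$, and it begins at a Thurston pair.

\subsection{Proof of Proposition \ref{induction}}

We use induction on $n$.
If $n=0$, then $\omega=0$, and we keep $\Lambda$ fixed while $t$ decreases to $0$.

Let $n>0$. Choose $m(n,\ell)\ge2n$ so that Proposition \ref{twist} applies with $m'=m(n-1,\ell+1)$.
Fix $N$, $(U',\lambda')$ and $\hat q$ as in that proposition, and write $W'=W[N]$.

\subsubsection{Cutting}

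Let $D$ and $\nu$ be given by Theorem \ref{Donaldson}, and put $\omega_D=\omega|_D$. With $Y|_D$, this is an integral symplectic manifold.
The normal circle bundle $Y_\perp\to D$ has Euler class $\nu[\omega_D]$, so it has a connection form $\gamma$ with $d\gamma=-\nu\omega_D$.
By the symplectic neighborhood theorem, a neighborhood of $D$ is a disc bundle in $Y_\perp\times_{S^1}\C$, with area coordinate $x=\pi|z|^2$, on which
\begin{equation}\label{tube}
\omega=\omega_D+d(x\gamma)=(1-\nu x)\,\omega_D+dx\wedge\gamma .
\end{equation}
On this neighborhood, radial parallel transport identifies $Y$ with the pull-back of $Y|_D$, and then $\alpha=\alpha|_D+x\gamma$. Indeed, the difference of the two sides is a closed $1$-form which vanishes on $D$ and on radial vectors.
We choose $A$ to be pulled back from $D$ on this neighborhood.

Let $(Q',A')=(Q|_D\times_DY_\perp,\ (A|_D,\gamma))$. This is a principal $T'$-bundle with connection over $D$, and it does not depend on $k$.
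Fix $J_D$ tamed by $\omega_D$.
Take $k$ so large that the induction hypothesis applies to $W'$ and $(D,\omega_D,J_D,Q',A')$, and put
\[
\tilde X=Q_k'\times_{T'}W',\qquad \tilde B=Y_\perp\times_{S^1}\Sigma,\qquad E=\{u=N\}\subset\tilde B .
\]
The manifold $\tilde X$ is a $W'$-bundle over $D$.
It is also a $W$-bundle over $\tilde B$, associated with $\tilde Q=Q_k'\times_{T'}Q_\Sigma$.
The connections $A_k'$ and $A_\Sigma$ determine a connection $\tilde A$ on $\tilde Q$.
Over $\{u<N\}$, the bundle $\tilde Q$ is the pull-back of $Q_k|_D$, and
\[
\tilde A=A_k|_D+u\gamma\,h .
\]
Comparing with \eqref{lambda'}, we see that $\Lambda_{\tilde A}=\Lambda_{A_k'}$.
So the two descriptions of $\tilde X$ give the same model at infinity.
On $\tilde X$, regularity will always refer to all $\ell+1$ marked hypersurfaces. The last of these is $\tilde X|_E$.

Put $x_0=N/k$, and enlarge $k$ so that $\nu x_0<\frac12$ and $\{x\le2x_0\}$ lies in our neighborhood of $D$.
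Setting $u=kx$ identifies $\tilde B-E$ with $\{x<x_0\}\subset B$, and it identifies $(\tilde Q,\tilde A)$ with $(Q_k,A_k)$ over this set. Hence
\begin{equation}\label{identify}
\tilde X-\tilde X|_E\ =\ X|_{\{x<x_0\}} .
\end{equation}
The form \eqref{tube} extends to a symplectic form $\tilde\omega$ on $\tilde B$, which is the symplectic cut of $B$ at $x=x_0$. The curvature of $\tilde A$ is $F_{A|_D}+k\tilde\omega h$.

Let $\tilde J$ be $J_D$ on the $\gamma$-horizontal spaces of $\tilde B$ and the standard complex structure on the spheres.
Then $\tilde\omega$ tames $\tilde J$, and $\omega_D(v,\tilde Jv)\ge0$ for all $v$.
By \eqref{mu} and \eqref{tube}, $\tilde A$ is $\tilde J$-positive for large $k$.

Choose an equivariant map $q':Q_k'\to U'$, and let $\Lambda'=\Lambda_{A_k',q'}$. This form is fibred over $D$.
By Proposition \ref{twist}(a), it is also fibred over $\tilde B$, for the map $\tilde q:\tilde Q\to U$ induced by $q'$ and $\hat q$.
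By Proposition \ref{twist}(c), $\tilde q$ is independent of $x$ near $x=x_0$.
Its restriction to $\{x<x_0\}$ therefore extends smoothly across $x=x_0$, and then to an equivariant map $q:Q_k\to U$.

The fibred forms $\Lambda=\Lambda_{A_k,q}$ on $X$ and $\tilde\Lambda=\Lambda_{\tilde A,\tilde q}$ on $\tilde X$ agree under \eqref{identify}.
The second is regular along $\tilde X|_E$, again by (c).
By Lemma \ref{Thurston}, we can choose $t_0>0$ such that $(\Lambda,t_0\omega)$ is a Thurston pair over $B$, and $(\Xi,t_0\tilde\omega)$ is a Thurston pair over $\tilde B$ for every $\Xi$ on the segment from $\tilde\Lambda$ to $\Lambda'$.

\subsubsection{Deforming}

We construct a path of admissible pairs $(\Xi_s,\ a_s\tilde\omega+b_s\omega_D)$ on $\tilde X$ which begins at $(\tilde\Lambda,t_0\tilde\omega)$.
All forms on $\tilde B$ that we use are rotation invariant, so the operations of Lemma \ref{operations} preserve regularity along $\tilde X|_E$ as well.

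{\it Step 1.} Move $\Xi$ along the segment from $\tilde\Lambda$ to $\Lambda'$, keeping $(a,b)=(t_0,0)$.

{\it Step 2.} Increase $b$ to a large number $\bar b$. The form $R(\Lambda')+t_0\tilde\omega+b\omega_D$ continues to tame $\tilde J$.

{\it Step 3.} Decrease $a$ to $0$.
For $0\le a\le t_0$, the form $d\Lambda'+a\tilde\omega$ is non-degenerate on the fibres of $\tilde X\to D$, by Proposition \ref{twist}(b).
So on any given compact set, adding $\bar b\omega_D$ makes it symplectic once $\bar b$ is large.
Outside a fixed compact set, $R(\Lambda')$ tames $\tilde J$, and $d\Lambda'+a\tilde\omega+b\omega_D$ is symplectic for all $a,b\ge0$.
We also take $\bar b$ so large that $(\Lambda',\bar b\omega_D)$ is a Thurston pair over $D$.

{\it Step 4.} The induction hypothesis gives a path of admissible pairs with $a=0$, along which $b$ goes from $\bar b$ to $0$.
By Lemma \ref{operations}(b), there is $\epsilon>0$ such that all these pairs remain admissible when $a\tilde\omega$ is added, for $|a|\le\epsilon$.
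Follow this path, but stop before its end, at a value $b_*\in(0,\epsilon]$.

{\it Step 5.} Decrease $a$ from $0$ to $-b_*$.

\medskip
The form $a\tilde\omega+b\omega_D$ restricts to $(a+b)\omega_D$ on $D$ and to $e\,\omega_D$ on $E$, where
\[
e=a+b-\nu x_0a .
\]
Along our path, $a+b$ is positive until the last moment, when it vanishes.
On the other hand, $e$ is positive throughout, including at the end.
We may therefore rescale by Lemma \ref{operations}(a), without changing the initial pair, so that $e_s$ is constant. Its value is $t_0(1-\nu x_0)$.
Writing $c_s=(a_s-t_0)x_0$ and $t_s=a_s+b_s$ for the rescaled path, we have
\begin{equation}\label{ts}
t_s=t_0+\nu c_s,\qquad c_0=0,\qquad t_s>0\text{ for }s<1,\qquad t_1=0 .
\end{equation}
Moreover, using $d\gamma=-\nu\omega_D$,
\[
a_s\tilde\omega+b_s\omega_D=t_0\tilde\omega+(a_s-t_0)\big(\tilde\omega-(1-\nu x_0)\omega_D\big)=t_0\tilde\omega+(a_s-t_0)\,d\big((x-x_0)\gamma\big).
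\]

Let $\chi(x)$ be a function equal to $1$ near $0$ and to $0$ near $x_0$, and put $\tau=-d(\chi\gamma)$.
This extends to a Thom form of $D$, supported in $\{x<x_0\}$.
The $1$-form $(x-x_0+x_0\chi)\gamma$ is smooth on all of $\tilde B$, since it equals $x\gamma$ near $D$ and $(x-x_0)\gamma$ near $E$. Its differential is $d((x-x_0)\gamma)-x_0\tau$.
So Lemma \ref{operations}(c) turns our path into a path of admissible pairs
\[
(\Xi_s,\ t_0\tilde\omega+c_s\tau),\qquad \Xi_0=\tilde\Lambda .
\]

\subsubsection{Gluing}

We now make the path constant near $\tilde X|_E$.
Let $\Omega_s=d\Xi_s+t_0\tilde\omega+c_s\tau$, and define $Z_s$ by $\iota_{Z_s}\Omega_s=-\dot\Xi_s$.
This vector field is regular and compactly supported. Its flow $F_s$ is thus regular and preserves $\tilde X|_E$.
We have $\frac{d}{ds}F_s^*\Omega_s=\dot c_sF_s^*\tau$ and
\[
F_s^*\tau=\tau+d\vartheta_s,\qquad \vartheta_s=\int_0^sF_{s'}^*(\iota_{Z_{s'}}\tau)\,ds' .
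\]
The forms $\vartheta_s$ are regular and compactly supported. They vanish over a neighborhood of $E$, because $\tau$ does.
Consequently
\[
F_s^*\Omega_s=d\Xi_s'+t_0\tilde\omega+c_s\tau,\qquad \Xi_s'=\tilde\Lambda+\int_0^s\dot c_{s'}\vartheta_{s'}\,ds' .
\]
So the pairs $(\Xi_s',t_0\tilde\omega+c_s\tau)$ are admissible, and over a neighborhood of $E$ they all equal $(\tilde\Lambda,t_0\tilde\omega)$.

Transfer them to $X|_{\{x<x_0\}}$ by \eqref{identify}, and extend them by $(\Lambda,t_0\omega)$ over the rest of $B$.
We obtain a path of admissible pairs on $X$, with second entry $t_0\omega+c_s\tau$, which begins at the Thurston pair $(\Lambda,t_0\omega)$.

Finally, on $B$ we have $[\tau]=PD[D]=\nu[\omega]$, so $\nu\omega=\tau+d\beta$ for some $1$-form $\beta$.
Apply Lemma \ref{operations}(c) with $\beta_s=c_s\beta$. By \eqref{ts}, the second entry becomes $t_s\omega$, and this is the required path. \qed

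\subsection{Proofs of the Main Results}

\begin{proof}[Proof of Theorem \ref{MAIN}]
Apply Proposition \ref{induction} to the cone $\C$, with the $m(n,0)$-filling $\lambda_v=\lambda_0$, and to the trivial bundle $Q$ with the trivial connection.
Then $X=X_k$, $\Lambda_{A_k}=\rho\alpha_k$, and $(\rho\alpha_k,\omega)$ is a Thurston pair.
The end of the resulting path is the desired form $\Lambda$.
For large $\rho_1$, the disc bundle $\{\rho\le\rho_1\}$ is a Liouville filling with boundary contact form $\rho_1\alpha_k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{section}]
Let $(M,\Omega)$ be the symplectic cut of $(X_k,\rho_1^{-1}d\Lambda)$ at $\rho=\rho_1$, for large $\rho_1$.
It is an $S^2$-bundle over $B$, and the section $B_\infty$ created by the cut carries the form $k\omega$.
On $M-B_\infty$, the form $\Omega$ has the primitive $\rho_1^{-1}\Lambda$, whose integral over small positively oriented meridians of $B_\infty$ tends to $-1$.
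By Stokes' theorem, the area of a closed surface transverse to $B_\infty$ equals its intersection number with $B_\infty$. Thus $[\Omega]=PD[B_\infty]$.
The Poincar\'e dual of the zero section is non-zero on the fibres, and it restricts to zero on $B_\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lens}]
Only the statement about Stein fillings remains. It follows from a standard Lefschetz type argument, which we include for completeness.

Suppose $Y_k$ has a Stein filling. Close it up with a disc bundle to get a closed oriented manifold $M\supset B$.
The Euler class of the normal bundle of $B$ is $kc$, where $c$ is an integral lift of $[\omega]$.
The manifold $M$ is obtained from the disc bundle by attaching handles of index at least $n+1\ge3$.
Hence $H^2(M,B;\Z)=0$ and $H^3(M,B;\Z)$ is torsion free.
Since $kc$ is the restriction of $PD[B]$, it follows that $c$ extends to a class $\tilde c\in H^2(M;\Z)$, and that $PD[B]=k\tilde c$.
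Therefore
\[
\int_B\omega^n=k\,\langle\tilde c^{\,n+1},[M]\rangle ,
\]
which is impossible when $k>\int_B\omega^n$.
The lens spaces are the case $B=\C P^n$, $Y=S^{2n+1}$.
\end{proof}

\end{document}
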